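\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\W}{\mathcal W}
\newcommand{\Ws}{\mathcal W^{s}}
\newcommand{\Wh}{\widehat{\mathcal W}}
\newcommand{\OO}{\mathcal O}
\newcommand{\SSS}{\mathcal S}
\newcommand{\sL}{\mathcal L}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
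\newcommand{\cc}{\mathfrak c}
\newcommand{\rr}{\mathfrak r}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ms}{SS}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{Descent for wrapped Fukaya categories\\ beyond the Weinstein case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the sectorial descent theorem of Ganatra--Pardon--Shende to arbitrary Liouville manifolds with arbitrary closed stops. To each open subset we assign a dualizable category, built from Floer theory, which contains its once stabilized wrapped Fukaya category as a full subcategory. We prove that (1) these categories satisfy descent for every covering cut out by Poisson commuting functions with complete flows, in particular for sectorial coverings, and that (2) the enlargement is unnecessary when the core of the $2n$-dimensional manifold has $(n+1)$-dimensional Hausdorff measure zero. We also show that (3) this threshold is sharp: for a sectorial covering with smooth core of dimension $n+1$, wrapped Fukaya categories can violate descent, even after idempotent completion and any number of stabilizations.
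\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

The purpose of this paper is to prove a local-to-global principle for wrapped Floer theory which assumes nothing about the Liouville flow. For a sectorial covering $X=X_1\cup\dots\cup X_k$, with intersections $X_I=\bigcap_{i\in I}X_i$, there is a functor
\begin{equation}\label{gps}
\colim_{\varnothing\ne I\subseteq\{1,\dots,k\}}\W(X_I)\to\W(X).
\end{equation}
Ganatra, Pardon, and Shende proved that it is an equivalence of pre-triangulated envelopes when all strata of the covering are Weinstein \cite[Theorem 1.35]{GPS2}.

Without that hypothesis their conclusion is false, already when $X$ is a cotangent bundle (Theorem \ref{counter}): the pieces may contain too few Lagrangians. Our main result (Theorem \ref{descent}) is that descent holds in general once the missing objects are supplied. The enlarged categories have the same morphisms between Lagrangians as before (Theorem \ref{compare}). The covering need not be sectorial or even cylindrical, and the stop may be any closed set. When the core is small, as it is in the Weinstein case, the enlarged category is just the category of modules over the original one (Theorem \ref{slender}).

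Earlier gluing results for wrapped categories concern Weinstein pieces \cite{GPS2,As,HS}, or take a stop removal property as a hypothesis \cite{Sy}. Microsheaves satisfy descent on the core of any Liouville manifold \cite{NS}, but their comparison with Floer theory in \cite{GPS3} requires a subanalytic isotropic core and a stable polarization. Poisson commutativity as a condition for descent is due to Varolgunes \cite{Va}. Abouzaid, Groman, and Varolgunes \cite{AGV} recently proved such a theorem for Fukaya categories with supports in closed symplectic manifolds. Their categories are contravariant and all have the same global Lagrangians as objects. Ours are covariant, and descent includes the assertion that local objects generate.

The proof in \cite{GPS2} adds stops along the walls of the covering and removes them again, which requires a generic Legendrian to miss the cores of the walls. We work instead in the symplectization of $X\times\RR$, and take an inverse limit over all stops to obtain a category $\OO$ with no wrapping. The geometric input is an excision lemma: if a Lagrangian is pushed forward at infinity by a small bump, the cone of the continuation map can be computed on a small disk near the bump. It follows that wrapping in an open set amounts to killing the small disks in that set. This operation makes sense even for Lagrangians which cannot be moved off the stop. Next, given commuting open sets $V_1,V_2\subseteq X$ and a Lagrangian over $V_2$, we can send its part over $V_1$ to $-\infty\in\RR$ by isotopies supported over $V_1\cap V_2$. The projections onto the subcategories attached to $V_1$ and $V_2$ therefore commute, and descent follows.

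Several ideas here are borrowed from sheaf theory. The extra variable is Tamarkin's \cite{Ta}. The small cones imitate the lenses of Guillermou--Viterbo \cite{GV}, and projections are computed by wrapping as in Kuo \cite{Ku} and Kuo--Shende--Zhang \cite{KSZ}. The passage to a dualizable category follows the pattern of \cite{Ef,KZ}. Sheaves themselves appear only in the counterexample.

\section{Statement of results}

\subsection{Wrapped Fukaya categories of open subsets}

We work over a commutative ring, with gradings in $\ZZ$ or $\ZZ/2$. Lagrangians are exact, cylindrical at infinity, and equipped with grading and orientation data. We replace each $A_\infty$-category by the stable $\infty$-category of its twisted complexes, and all limits and colimits are $\infty$-categorical. Generation of a small category does not allow summands; split-generation does.

Fix a Liouville manifold $(X,\lambda)$ of dimension $2n>0$, with Liouville vector field $Z$, and a closed subset $\rr\subseteq\partial_\infty X$. The \emph{relative core} $\cc\subseteq X$ consists of the points whose forward trajectory is bounded or tends to $\rr$. For a $Z$-invariant open set $V$, let $\W(V)$ be the category generated by the Lagrangians in $V$ avoiding $\rr$, with wrapping in $\partial_\infty V\setminus\rr$. If $V$ is the interior of a Liouville sector, this is the partially wrapped Fukaya category of that sector \cite[Lemma 3.7]{GPS2}.

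Put $E=X\times\CC$, with the radial Liouville form on $\CC$. The subset $X\times\CC_{\operatorname{Re}>0}$ is the symplectization $SY$ of the open subset
\[
Y=(X\times\RR_z,\ \lambda+dz)\subseteq\partial_\infty E .
\]
For an open set $N\subseteq Y$, write $\W_N=\W(E,\partial_\infty E\setminus N)$. For any open $V\subseteq X$, put
\[
\Omega_V=V\times\RR,\qquad N_V=\Omega_V\setminus(\cc\times\{0\}).
\]

\begin{definition}
The \emph{stabilized wrapped Fukaya category} $\Ws(V)\subseteq\W_{N_V}$ is the subcategory generated by the Lagrangians contained in the symplectization of $\Omega_V$.
\end{definition}

The name is justified by the equivalence $\Ws(X)=\W(X\times T^*[0,1])$ of Lemma \ref{phi}.

\subsection{Descent for involutive coverings}

\begin{definition}
An open covering $V=V_1\cup\dots\cup V_k$ of an open subset of $X$ is \emph{involutive} if $V_i=\{\rho_i>0\}$ for smooth functions $\rho_i:X\to\RR$ which Poisson commute and have complete Hamiltonian flows. We write $V_I=\bigcap_{i\in I}V_i$.
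\end{definition}

\begin{example}
If $\pi:X\to\RR^m$ is proper and its components Poisson commute, then the inverse images of any finitely many open sets form an involutive covering of their union.
\end{example}

\begin{example}\label{straight}
Let $X_1,\dots,X_k$ be a sectorial covering of a Liouville sector $X_0$. The hypersurfaces $\partial X_0,\dots,\partial X_k$ have Poisson commuting collar coordinates $t_0,\dots,t_k$, which we take to be positive on the inside. Call the covering \emph{straight} if the Liouville form splits in the resulting charts $F\times T^*\RR^j$ around their intersections. This can always be arranged by a deformation \cite[Lemmas 12.7 and 12.12]{GPS2}. Then $X_0$ is a $Z$-invariant subset of its convex completion $X$.

Let $\chi$ vanish on $\RR_{\le0}$, increase strictly on a short interval $[0,\delta]$, and equal $1$ afterwards. Extend each $\chi(t_i)$ beyond the collar by $0$ and $1$. The functions $\rho_i=\chi(t_0)\chi(t_i)$ commute, and their flows are complete since they are $Z$-invariant. So the interiors of the $X_i$ form an involutive covering of the interior of $X_0$.
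\end{example}

In Definition \ref{bigdef} we construct a presentable stable category $\Wh(V)$, covariantly functorial in the open set $V\subseteq X$. It is dualizable, and for the interior of a $Z$-invariant subsector it depends only on that stopped subsector.

\begin{theorem}[Descent]\label{descent}
For any Liouville manifold $X$, any closed stop $\rr$, and any involutive covering $V=V_1\cup\dots\cup V_k$, the functor
\[
\colim_{\varnothing\ne I\subseteq\{1,\dots,k\}}\Wh(V_I)\to\Wh(V)
\]
is an equivalence, the colimit being taken in presentable stable categories.
\end{theorem}

\begin{theorem}[Comparison]\label{compare}
There are fully faithful functors $\Ws(V)\hookrightarrow\Wh(V)$, natural in $V$, with values in compact objects. For $Z$-invariant $V$ there is also a fully faithful K\"unneth functor $\W(V)\hookrightarrow\Ws(V)$.
\end{theorem}

In particular, wrapped Floer cohomology between any two Lagrangians in any Liouville sector is computed by the colimit of the categories attached to the pieces of any straight sectorial covering.

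\subsection{Slender cores}

\begin{definition}
A subset of a $2n$-dimensional symplectic manifold is \emph{slender} if its $(n+1)$-dimensional Hausdorff measure is zero.
\end{definition}

The relative core of a Weinstein manifold with a mostly Legendrian stop has dimension at most $n$, so it is slender. The relative core is still slender if the stop consists of a Cantor set of Reeb pushoffs of a Legendrian, provided that Cantor set has length zero.

\begin{theorem}[Descent for slender cores]\label{slender}
If $\cc\cap V$ is slender, then $\Wh(V)=\Ind\Ws(V)$, and for every involutive covering of $V$ the functor $\colim_I\Ws(V_I)\to\Ws(V)$ is an equivalence of small stable categories.
\end{theorem}

This goes beyond \eqref{gps} even for Weinstein $X$, since the covering need not be sectorial. For sectorial coverings it takes the following form.

\begin{corollary}\label{sectorial}
Let $X_1,\dots,X_k$ be a sectorial covering of a $2n$-dimensional Liouville sector $X_0$. Suppose that for each stratum cut out by $\partial X_0,\dots,\partial X_k$, the convex completion of its symplectic reduction can be deformed to have slender core. Let $\rr$ be a stop of $n$-dimensional Hausdorff measure zero which avoids a neighborhood of these hypersurfaces. Then, with stops $\rr\times(0,1)$ understood,
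\[
\colim_I\W(X_I\times T^*[0,1])\xrightarrow{\sim}\W(X_0\times T^*[0,1]).
\]
\end{corollary}

Every covering and stop allowed in \cite[Theorem 1.35]{GPS2} satisfies these hypotheses. In that Weinstein case, the factor $T^*[0,1]$ changes none of the categories \cite[Corollary 1.18]{GPS2}.

\subsection{Failure of descent}

\begin{theorem}[Sharpness]\label{counter}
Take coefficients in a field. There is a Liouville $6$-manifold $X$, deformation equivalent to a cotangent bundle, whose core is a compact smooth $4$-manifold with boundary, and which has a straight sectorial covering $X=X_1\cup X_2$ with the following properties.
\begin{enumerate}
\item[(i)] For each $m\ge0$, the images of the two categories $\W(X_i\times T^*[0,1]^m)$ do not split-generate $\W(X\times T^*[0,1]^m)$.
\item[(ii)] The images of the $\Ws(X_i^\circ)$ do not split-generate $\Ws(X)$, and for at least one $i$ the category $\Wh(X_i^\circ)$ is strictly larger than $\Ind\Ws(X_i^\circ)$.
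\end{enumerate}
\end{theorem}

Thus ``measure zero'' cannot be relaxed to ``finite measure'' in Theorem \ref{slender}, and Theorem \ref{descent} does need an enlargement of the wrapped category.

\subsection{Remarks on organization and scope}

We construct $\OO$ in \S\ref{inf} and prove excision in \S\ref{exc}. Theorem \ref{descent} is proved in \S\ref{des}, Theorem \ref{compare} in \S\ref{cmp}, the results on slender cores in \S\ref{sle}, and Theorem \ref{counter} in \S\ref{cex}. We use the foundations in \cite{GPS1,GPS2}, but not the descent theorem proved there, and we count no new holomorphic curves.

We do not prove that $\Wh$ is invariant under deformation of $\lambda$. Nor do we make the K\"unneth functors coherently natural in $V$, which is why Corollary \ref{sectorial} is stated after one stabilization.

\section{The infinitesimal Fukaya category}\label{inf}

\subsection{Background}\label{back}

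We write $\partial L$ for $\partial_\infty L$. The following facts are taken from \cite{GPS2}.
\begin{enumerate}
\item[(W1)] (\S2.4 and Lemma 3.1.) The group $HF^\bullet(L,K)$ is invariant under isotopies keeping $\partial L$ and $\partial K$ disjoint. A positive isotopy $L\leadsto L'$ has a continuation element in $HF^0(L',L)$. These elements are deformation invariant, multiply under concatenation, and induce the invariance isomorphisms when those are defined. The categories $\W_N$ are strictly functorial in $N$. The cohomology $HW_N^\bullet(L,K)$ of their morphisms is the direct limit of $HF^\bullet(L',K)$ over positive isotopies $L\leadsto L'$ with boundary in $N$, and equally the direct limit over negative isotopies of $K$. The maps $HF^\bullet\to HW_N^\bullet$ respect products.
\item[(W2)] (Lemma 2.2.) A positive isotopy $L_t$ is cofinal for $N$ if $\int\min\alpha(\partial_t\partial L_t)\,dt=\infty$ for some contact form $\alpha$ on $N$. This holds if $\partial L_t$ eventually leaves every compact subset of $N$.
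\item[(W3)] (Theorem 1.10.) If a positive isotopy $L\leadsto L'$ crosses the stop exactly once, transversally, at a smooth Legendrian point $p$, then the cone of the continuation map $L'\to L$ is the linking disk at $p$.
\end{enumerate}

In \S\S\ref{inf}--\ref{sle}, Lagrangians lie in $SY\subseteq E$ unless stated otherwise. The \emph{shadow} $|L|\subseteq Y$ is the projection of $L$; it is compact and contains $\partial L$. Contact isotopies of $Y$ act on Lagrangians through their lifts to $SY$. A superscript $s$ denotes translation by $s$ in the Reeb direction $z$. By Sard's theorem, $\partial L^s$ and $\partial K$ are disjoint for almost every $s$. We call the ordered pair $(L,K)$ \emph{tame} if they are disjoint for all small $s>0$.

\subsection{The inverse limit over stops}

Let $\sL$ be a finite set of Lagrangians, and let $\partial\sL$ be the union of their boundaries.

\begin{definition}
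Let $\OO_\sL$ be the stable subcategory generated by $\sL$ in $\lim_{N\supseteq\partial\sL}\W_N$, where $N\subseteq Y$ ranges over open sets. Enlarging $\sL$ restricts the limit to fewer $N$, which gives functors $\OO_\sL\to\OO_{\sL'}$ for $\sL\subseteq\sL'$. Put $\OO=\colim_\sL\OO_\sL$.
\end{definition}

\begin{lemma}\label{homs}
The functors $\OO_\sL\to\OO$ are fully faithful. Suppose $L,K\in\sL$ and $\partial L^s\cap\partial K=\varnothing$ for $0<s\le\eps$. Then
\[
H^\bullet\Hom_\OO(L,K)=HF^\bullet(L^\eps,K).
\]
This group maps isomorphically to $HW_N^\bullet(L,K)$ whenever $N\supseteq\partial\sL$ contains $\partial L^s$ for $0\le s<\eps$ and misses $\partial L^\eps$.
\end{lemma}

\begin{proof}
Fix any $L,K\in\sL$, and call $(N,\eps)$ \emph{adapted} if it satisfies the last condition. For an adapted pair, $\{L^s\}_{s<\eps}$ is cofinal by (W2), and $\partial L^\eps$ misses $\partial K$. Hence $HW_N^\bullet(L,K)=HF^\bullet(L^\eps,K)$. Given any $N\supseteq\partial\sL$, the pair $(N\setminus\partial L^\eps,\eps)$ is adapted for almost every small $\eps$.

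For $\sL\subseteq\sL'$ we may therefore choose decreasing neighborhood bases $N_j\subseteq N_j'$ of $\partial\sL$ and $\partial\sL'$ adapted to one sequence $\eps_j\downarrow0$. The two towers of morphism complexes are termwise quasi-isomorphic, so their limits agree. Their cohomology is the tower of groups $HF^\bullet(L^{\eps_j},K)$ and continuation maps. Under the disjointness hypothesis this tower is constant by (W1), which gives the remaining claims.
\end{proof}

\subsection{Continuation morphisms}

Let $\{L_s\}_{0\le s\le1}$ be an isotopy from $L$ to $L'$ which is non-negative at infinity, and suppose $(L',L)$ is tame. The isotopy $(L_s)^{s\eps}$ is positive, so by Lemma \ref{homs} its continuation element defines a morphism $L'\to L$ in $\OO$. Its image in $\W_N$ is $L'\xleftarrow{\sim}(L')^\eps\to L$.

By the same lemma, an identity between morphisms of a tame pair can be checked in a single $\W_N$. So continuation morphisms compose under concatenation whenever the three pairs involved are tame. In particular, compactly supported isotopies give isomorphisms in $\OO$. Likewise, composition among Lagrangians with pairwise disjoint boundaries is the Floer product.

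A \emph{standard chart} for $L$ identifies a neighborhood of $\Lambda=\partial L$ with a fiberwise convex neighborhood of the zero section in $J^1\Lambda$, preserving the contact form. For a function $g$ whose $1$-jet lies in the chart, let $L_g$ be obtained by dragging the boundary of $L$ linearly to $j^1g$. If $g\le g'$, then $(L_{g'},L_g)$ is tame. By convexity, the resulting morphisms $L_{g'}\to L_g$ are closed under composition.

\section{Excision and fragmentation}\label{exc}

\subsection{Elementary isotopies}

Fix a smooth radial function $b\ge0$ on $\RR^n$ which is positive exactly on $\{|x|<1\}$, and whose only critical point there is a nondegenerate maximum $b(0)=1$. An isotopy $L\leadsto L'$ is \emph{elementary} if its boundary is $\{j^1(scb)\}_{0\le s\le1}$ for some $c>0$, in some standard chart and some coordinate disk $\{|x|\le3\}\subseteq\partial L$. Its \emph{footprint} is the set swept out by this disk.

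\begin{lemma}[Excision]\label{excision}
Let $L\leadsto L'$ be elementary, with footprint in an open set $O\subseteq Y$. There is an elementary isotopy $U\leadsto U'$ of Lagrangian disks with shadows in $O$ such that $L'\to L$ and $U'\to U$ have isomorphic cones in $\OO$. The cones remain isomorphic if all four Lagrangians are moved by an isotopy of $Y$ preserving the contact form.
\end{lemma}

\begin{proof}
Write $\Lambda=\partial L$ and $\Lambda'=\partial L'$, and use coordinates $(x,p,z)$ on $J^1\{|x|<3\}$. Put $w=(4-|x|^2)^{3/2}$. The Legendrian unknot with front $z=\pm w$ bounds an exact Lagrangian disk in the symplectization of this jet space \cite[\S5.3]{GPS2}. Choose a smooth radial function $v$ which equals $w$ for $|x|\le3/2$, and such that $v-w$ has positive radial derivative for $3/2<|x|\le2$. Apply to the disk the contactomorphism which subtracts $j^1v$ and then multiplies $(p,z)$ by a small $\eta>0$. This gives a disk $U$ with shadow in $O$.

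The upper sheet $\eta(w-v)$ of $\partial U$ agrees with $\Lambda$ for $|x|\le3/2$ and has $p\ne0$ elsewhere. The lower sheet $-\eta(w+v)$ lies in $\{z\le-c'\}$ for some $c'>0$. Let $U\leadsto U'$ be an isotopy with shadows in $O$ which moves the upper sheet by $j^1(scb)$.

Put $\Sigma=\Lambda\cup\Lambda'\cup\partial U$, which also contains $\partial U'$. The lengths of the nonconstant Reeb chords of $\Sigma$ are bounded away from zero. Indeed, short chords stay in the chart, and each of the three embedded Legendrians has a shortest chord. The only chord between $\Lambda$ and $\Lambda'$ in the chart has length $c$. Any remaining chord joins the lower sheet to $\Lambda\cup\Lambda'$, and has length at least $c'$.

Take $\eps$ smaller than $c'$ and than all chord lengths, and put $N=Y\setminus\Sigma^\eps$. By Lemma \ref{homs}, the functor $\OO_{\{L,L',U,U'\}}\to\W_N$ is fully faithful. Each of the two isotopies meets $\Sigma^\eps$ exactly once, at the point $(0,0,\eps)$ and time $s=\eps/c$. Near that point $\Sigma^\eps$ is the smooth Legendrian $\Lambda^\eps$, and the crossing is transverse because the maximum of $b$ is nondegenerate. These properties survive the small Reeb perturbation which makes the isotopies positive. By (W3), both cones are the linking disk at $(0,0,\eps)$, for suitable grading and orientation data on $U$. Full faithfulness lifts this isomorphism to $\OO$. The argument is unchanged if everything is moved by an isotopy preserving the contact form.
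\end{proof}

\subsection{Fragmentation}

\begin{definition}
A Lagrangian $L$ is \emph{displaceable in} an open set $\Omega\supseteq|L|$ if the flow of some contact Hamiltonian $h\ge0$ with compact support in $\Omega$ carries $|L|$ off itself. Let $\OO(\Omega)\subseteq\OO$ be the subcategory split-generated by such Lagrangians.
\end{definition}

If $\Omega=V\times\RR$, every Lagrangian with shadow in $\Omega$ is displaceable in $\Omega$: cut off the Reeb flow. The same holds if $\Omega$ is a round ball about the origin of a Darboux chart: conjugate a short cut-off Reeb translation by a cut-off contact contraction.

Given a family $\mathcal U$ of open subsets of $Y$, call an elementary isotopy \emph{small} if its footprint lies in such a ball inside a member $\Omega$ of $\mathcal U$. By Lemma \ref{excision}, its cone is then generated by two disks displaceable in $\Omega$.

\begin{lemma}[Fragmentation]\label{frag}
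\leavevmode
\begin{enumerate}
\item[(a)] Let $g\le g'$ be functions in a standard chart. Suppose $\mathcal U$ covers the segments from $j^1g(x)$ to $j^1g'(x)$ for $x\in\supp(g'-g)$. Then there are functions $g''$ arbitrarily $C^\infty$-close to $g'$ such that $L_{g''}$ is reached from $L_g$ by finitely many small elementary isotopies through graphs. The same holds for $g\ge g'$, with the elementary isotopies run backwards.
\item[(b)] Let $h\ge0$ have compact support covered by $\mathcal U$, and let $\phi^T$ be its flow. Then Lagrangians arbitrarily close to $\phi^T(L)$ can be reached from $L$ by finitely many compactly supported isotopies and small elementary isotopies, the latter run backwards if $T<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), split $g'-g\ge0$ by a partition of unity into functions supported in coordinate charts. Convolve each with a normalized narrow rescaling of $b$, and replace the convolution by a Riemann sum. This approximates $g'-g$ in $C^\infty$ by a sum $f=f_1+\dots+f_r$ of positive multiples of narrow bumps centered in $\supp(g'-g)$. Add $f_1/m,\dots,f_r/m$ to $g$ in turn, and repeat $m$ times. Every intermediate function is within $O(1/m)$, in $C^1$, of the segment from $g$ to $g+f$. For large $m$ the footprints therefore have small diameter and lie close to the compact set assumed to be covered. The Lebesgue number lemma shows that the isotopies are small. The other sign is symmetric.

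For (b), divide the flow into short steps. We may assume that during each step the boundary stays graphical over its initial position. The graphs move monotonically, and only points of $\supp h$ move, so for short steps the covering hypothesis of (a) holds. These conditions persist for nearby Lagrangians. We can thus apply (a) to the steps in turn, with errors as small as we please. After each step, a compactly supported isotopy makes the Lagrangians close, and not only their boundaries.
\end{proof}

\begin{corollary}\label{local}
If $\Omega=\bigcup_i\Omega_i$, then the $\OO(\Omega_i)$ split-generate $\OO(\Omega)$.
\end{corollary}

\begin{proof}
Let $L$ be displaceable in $\Omega$. Lemma \ref{frag}(b) gives a morphism $L''\to L$ whose cone is generated by the $\OO(\Omega_i)$, with $|L''|\cap|L|=\varnothing$. This morphism is zero by Lemma \ref{homs}, so $L$ is a summand of its cone.
\end{proof}

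\begin{corollary}\label{cones}
Let $L\leadsto L'$ be a positive isotopy with boundary in an open set $N$, and with $\partial L\cap\partial L'=\varnothing$. Then the cone of $L'\to L$ lies in $\OO(N)$.
\end{corollary}

\begin{proof}
Subdivide the isotopy, and perturb it so that the boundaries at the division points are pairwise disjoint. This reduces us to a morphism $L_{g'}\to L_g$ with $g<g'$, in a standard chart inside $N$. Lemma \ref{frag}(a), applied to $g$ and $g'+\eps$, gives $g''>g'$ for which the composite $L_{g''}\to L_{g'}\to L_g$ is invertible in $\OO/\OO(N)$. So $L_{g'}\to L_g$ has a right inverse there. The same reasoning gives $L_{g''}\to L_{g'}$ a right inverse, and it already has a left inverse. Both morphisms are therefore invertible in the quotient.
\end{proof}

\section{Involutive descent}\label{des}

\subsection{The large wrapped category}

For a Lagrangian $L$, choose $\eps_j\downarrow0$ shorter than all Reeb chords of $\partial L$, and put
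\[
\hat L=\colim\,(L^{\eps_1}\to L^{\eps_2}\to\cdots)\in\Ind\OO .
\]
Up to isomorphism this is independent of the sequence. The continuation morphisms $L^\eps\to L$ factor through a morphism $\hat L\to L$.

\begin{definition}\label{bigdef}
For $\Omega\subseteq Y$ open, let $\SSS(\Omega)\subseteq\Ind\OO$ be the full stable subcategory generated under colimits by the objects $\hat L$ with $L$ displaceable in $\Omega$. For $V\subseteq X$ open, put
\[
\Wh(V)=\SSS(\Omega_V)/\SSS(N_V).
\]
\end{definition}

Let $P_\Omega:\Ind\OO\to\SSS(\Omega)$ be right adjoint to the inclusion, and put $q=P_Y$.

\begin{lemma}\label{cont}
The functors $P_\Omega$ preserve colimits, and $\Wh(V)$ is dualizable. Moreover $qL=\hat L$ for every Lagrangian $L$, so $q$ maps $\OO(\Omega)$ into $\SSS(\Omega)$.
\end{lemma}

\begin{proof}
We claim that $M$ lies in the right orthogonal $\SSS(\Omega)^\perp$ if and only if
\[
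H^\bullet\Hom(L,M)\to H^\bullet\Hom(L^\eps,M)
\]
vanishes for all $L$ displaceable in $\Omega$ and all $\eps>0$ shorter than the chords of $\partial L$. This is necessary because $L^\eps\to L$ factors through $\hat L$. It is sufficient because small translates of $L$ are again displaceable in $\Omega$, so the tower computing $\Hom(\hat L,M)$ eventually has zero transition maps on cohomology.

The objects $L$ and $L^\eps$ are compact in $\Ind\OO$, so this condition is closed under direct sums. Hence $P_\Omega$ preserves colimits. It follows that $\Wh(V)\simeq\SSS(\Omega_V)\cap\SSS(N_V)^\perp$ is a retract of $\Ind\OO$ through colimit preserving functors. Such retracts are dualizable \cite[\S D.7]{SAG}.

If $\partial K^\eps$ misses $\partial L$, then (W1) gives
\[
H^\bullet\Hom(K^\eps,\hat L)=\colim_jHF^\bullet(K^\eps,L^{\eps_j})=HF^\bullet(K^\eps,L).
\]
Taking the limit along a sequence of such $\eps$ gives $\Hom(\hat K,\hat L)=\Hom(\hat K,L)$ for every $K$. Since $\hat L\in\SSS(Y)$, this says that $qL=\hat L$.
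\end{proof}

\begin{remark}
The construction of $\Wh(V)$ involves only Lagrangians with shadow in $\Omega_V$, wrapped in open subsets of $\Omega_V$. If $V$ is the interior of a $Z$-invariant subsector $X_0$, these wrapped categories can be computed in the sector $X_0\times\CC$ \cite[Lemma 3.7]{GPS2}. So $\Wh(V)$ depends only on $X_0$ and its stop.
\end{remark}

\subsection{Commuting projections}

Fix an involutive covering. Abbreviate $\Omega_I=\Omega_{V_I}$ and $P_I=P_{\Omega_I}$.

\begin{proposition}\label{commute}
For nonempty $I$ and $J$, the functor $P_I$ maps $\SSS(\Omega_J)$ into $\SSS(\Omega_{I\cup J})$. Hence $P_I=P_{I\cup J}$ on $\SSS(\Omega_J)$.
\end{proposition}

\begin{proof}
By Lemma \ref{cont}, it suffices to treat $\hat K$ for a Lagrangian $K$ with shadow in $\Omega_J$. Choose compact sets $A_1\subseteq A_2\subseteq\cdots$ of $\Omega_I$ whose interiors cover it. We construct morphisms $K=K_0\to K_1\to\cdots$ in $\OO$, with cones in $\OO(\Omega_{I\cup J})$, such that $|K_j|\subseteq\Omega_J\setminus A_j$.

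Given $K_{j-1}$, choose $c>0$ so that $\rho_i>c$ on $|K_{j-1}|$ for $i\in J$, and $\rho_i>c$ on $A_j$ for $i\in I$. Let $\chi\ge0$ vanish on $(-\infty,c/2]$ and equal $1$ on $[c,\infty)$, and put
\[
h=\prod_{i\in I\cup J}\chi(\rho_i).
\]
The contact vector field of $h$ on $Y$ is $X_h+(h-\lambda(X_h))\partial_z$. Its flow $\phi^T$ is complete and preserves every $\rho_i$. If a trajectory meets both $|K_{j-1}|$ and $A_j$, then $\rho_i>c$ along it for all $i\in I\cup J$. There $h$ is locally $1$, so the trajectory is a translation in $z$ at unit speed. Thus $\phi^{-T}|K_{j-1}|\subseteq\Omega_J\setminus A_j$ for large $T$. Cut $h$ off away from the compact set swept out, so that it has compact support in $\Omega_{I\cup J}$. Lemma \ref{frag}(b) now produces $K_j$.

Put $K_\infty=\colim_jK_j\in\Ind\OO$. If $|L|\subseteq\Omega_I$, then $|L|$ misses $|K_j|$ for large $j$, so $\Hom(L,K_\infty)=0$ by Lemma \ref{homs}. Applying this to the translates of $L$ gives $\Hom(\hat L,qK_\infty)=\Hom(\hat L,K_\infty)=0$. So $qK_\infty\in\SSS(\Omega_I)^\perp$. The fiber of $\hat K\to qK_\infty$ lies in $\SSS(\Omega_{I\cup J})\subseteq\SSS(\Omega_I)$ by Lemma \ref{cont}. This fiber is therefore $P_I\hat K$.
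\end{proof}

\begin{proof}[Proof of Theorem \ref{descent}]
We first show that $\colim_I\SSS(\Omega_I)=\SSS(\Omega_V)$. A colimit of presentable categories is the limit along the right adjoints \cite[\S5.5.3]{HTT}. Its objects are thus the diagrams $(M_I)$, with $M_I\in\SSS(\Omega_I)$, whose maps $M_{I'}\to M_I$ for $I'\supseteq I$ identify $M_{I'}$ with $P_{I'}M_I$. The functor to $\SSS(\Omega_V)$ is $(M_I)\mapsto\colim_IM_I$, and its right adjoint is $M\mapsto(P_IM)$.

By Lemma \ref{cont} and Proposition \ref{commute},
\[
P_J\colim_IM_I=\colim_IP_JM_I=\colim_IM_{I\cup J}=M_J .
\]
The last equality holds because $I\mapsto I\cup J$ is a cofinal map to the poset of sets containing $J$, in which $J$ is terminal. So the unit of the adjunction is an isomorphism. The right adjoint is conservative, because the $\SSS(\Omega_{V_i})$ generate $\SSS(\Omega_V)$ by Corollary \ref{local} and Lemma \ref{cont}. The adjunction is thus an equivalence.

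Quotients are cofibers, so they commute with colimits. Hence $\colim_I\Wh(V_I)$ is the quotient of $\SSS(\Omega_V)$ by the subcategory generated by all the $\SSS(N_{V_I})$. By Corollary \ref{local} again, that subcategory is $\SSS(N_V)$.
\end{proof}

\section{Comparison with wrapped Floer cohomology}\label{cmp}

\begin{lemma}\label{zero}
A Lagrangian displaceable in $N$ is a zero object of $\W_N$.
\end{lemma}

\begin{proof}
Add a small Reeb translation to the displacing isotopy to make it positive. Its continuation element is invertible in $\W_N$, and lies in the Floer cohomology of two disjoint Lagrangians.
\end{proof}

Let $\A(V)\subseteq\OO$ be generated by the Lagrangians with shadow in $\Omega_V$ and boundary in $N_V$. It is the colimit of the $\OO_\sL$ over finite sets of such Lagrangians. The projections $\OO_\sL\to\W_{N_V}$ and the functor $q$ thus give functors
\begin{equation}\label{span}
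\Ws(V)\leftarrow\A(V)\to\Wh(V),
\end{equation}
both natural in $V$.

\begin{proof}[Proof of Theorem \ref{compare}]
Write $N=N_V$. Let $\mathcal C\subseteq\A(V)$ be the thick subcategory generated by the cones of positive isotopies through such Lagrangians whose endpoints have disjoint boundaries. Both functors in \eqref{span} kill $\mathcal C$, the second by Corollary \ref{cones}. We show that both are fully faithful on $\A(V)/\mathcal C$. The first is then an equivalence, and the second is the desired embedding.

Given $K$, choose a cofinal sequence $K=K_0\to K_1\to\cdots$ of negative wrappings in $N$, with shadows in $\Omega_V$ and pairwise disjoint boundaries. Put $K_\infty=\colim_jK_j\in\Ind\OO$. For any Lagrangian $L\in\A(V)$ we may pass to an interleaved sequence whose boundaries miss $\partial L$. Lemma \ref{homs} and (W1) then give
\begin{equation}\label{kinf}
H^\bullet\Hom(L,K_\infty)=HW_N^\bullet(L,K).
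\end{equation}
So $K_\infty$ is right orthogonal to $\mathcal C$, while the cone of $K\to K_\infty$ is a colimit of objects of $\mathcal C$. The left side of \eqref{kinf} therefore computes morphisms in $\A(V)/\mathcal C$. This proves the claim for the first functor.

By \eqref{kinf} and Lemma \ref{zero}, $K_\infty$ is right orthogonal to $\OO(N)$, so $qK_\infty\in\SSS(N)^\perp$. The cone of $\hat K\to qK_\infty$ lies in $\SSS(N)$ by Corollary \ref{cones}. Hence
\[
\Hom_{\Wh(V)}(\hat L,\hat K)=\Hom(\hat L,qK_\infty)=\lim_j\Hom(L^{\eps_j},K_\infty)=\Hom(L,K_\infty),
\]
where the last equality follows from \eqref{kinf}. This proves the claim for the second functor.

For compactness, let $M\in\SSS(\Omega_V)\cap\SSS(N)^\perp$ and fix a small $\eps$. By Corollary \ref{cones}, the composite
\[
\Hom(\hat L,M)\to\Hom(L^\eps,M)\to\Hom(\widehat{L^\eps},M)
\]
is an isomorphism. So on $\Wh(V)$ the functor $\Hom(\hat L,-)$ is a retract of one which preserves colimits.

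Finally, let $V$ be $Z$-invariant. Stop $X$ at $\rr\cup(\partial_\infty X\setminus\partial_\infty V)$, and stop $\CC$ at $\{+\infty\}\cup\partial_\infty\CC_{\operatorname{Re}\le0}$. Let $\gamma$ be an arc in the right half-plane linking $+\infty$; its endomorphisms are the coefficient ring. The complement $N'\subseteq\partial_\infty E$ of the product stop satisfies $N'\cap\Omega_V=N_V$. By \cite[Theorem 1.5]{GPS2}, the cylindrized product $L\mapsto L\mathbin{\tilde\times}\gamma$ embeds $\W(V)$ fully faithfully in $\W(E,\partial_\infty E\setminus N')$.

The proof of \cite[Proposition 7.5]{GPS2} gives wrappings $L_t\mathbin{\tilde\times}\gamma_t$ satisfying (W2) for $N'$. The primitives and cutoff functions used to cylindrize can be supported in $V$ and in the right half-plane. These wrappings then stay in $V\times\CC_{\operatorname{Re}>0}$, so they satisfy (W2) for $N_V$ as well. The products therefore have the same morphisms in $\Ws(V)$, and the embedding lifts to $\Ws(V)$.
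\end{proof}

\section{Slender cores}\label{sle}

\subsection{General position}

\begin{lemma}\label{generic}
Suppose $\cc\cap V$ is slender. Any finitely many compact Legendrians in $\Omega_V$ can be moved into $N_V$ by one arbitrarily small isotopy of $Y$ preserving the contact form.
\end{lemma}

\begin{proof}
Let $\Sigma$ be their disjoint union. The contact vector fields of compactly supported functions on $V$ preserve the contact form and span each tangent space of $\Omega_V$. Finitely many of them give a family $\psi_a$, for $a$ in a small ball $B\subseteq\RR^m$, such that the evaluation map $\Sigma\times B\to\Omega_V$ is a submersion. Its fibers have dimension $m-n-1$. The inverse image of $\cc\times\{0\}$ thus has $m$-dimensional Hausdorff measure zero, and so does its projection to $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{slender}]
Let $|L|\subseteq\Omega_V$. By Lemma \ref{generic}, each morphism $L^{\eps_j}\to L^{\eps_{j+1}}$ factors through a perturbation $L_j$ of an intermediate translate, with $\partial L_j\subseteq N_V$. Then $\hat L=\colim_jL_j$, and applying $q$ gives $\hat L=\colim_j\hat L_j$. So the compact objects $\Ws(V)$ generate $\Wh(V)$, and $\Wh(V)=\Ind\Ws(V)$. The same holds for each $V_I$. Since $\Ind$ preserves colimits, Theorem \ref{descent} shows that $\colim_I\Ws(V_I)\to\Ws(V)$ is fully faithful.

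It remains to show that the $\Ws(V_i)$ generate without taking summands. Let $L$ be a Lagrangian in $\Ws(V)$. Apply Lemma \ref{frag}(b) to a cut-off Reeb flow and the covering by the $\Omega_{V_i}$. This gives a finite chain from $L$ to a Lagrangian $L''$ with shadow in $\{z>0\}$. The successive cones are generated by finitely many disks, each with shadow in some $\Omega_{V_i}$. Use Lemma \ref{generic} to move the boundaries of all these Lagrangians into $N_V$ at once. This does not change the isomorphism class of $L$ in $\Ws(V)$. By the last sentence of Lemma \ref{excision}, it preserves the exact triangles, which now lie in $\A(V)$. Their images in $\Ws(V)$ show that the disks generate $L$, because $L''$ is zero by Lemma \ref{zero}.
\end{proof}

\subsection{Sectorial coverings}

\begin{lemma}\label{normal}
A covering as in Corollary \ref{sectorial} can be deformed to a straight covering for which $X_0$ has slender core.
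\end{lemma}

\begin{proof}
First straighten the covering. We treat the strata in order of increasing dimension, keeping the covering straight and making the core slender near each stratum treated.

Let $S$ be the symplectic reduction of the next stratum, with neighborhood $S\times T^*(-\delta,\delta)^J$. After shrinking $\delta$, the core of $S$ is slender in the collars $\{|t_j|<\delta\}$ of its faces, $j\notin J$. For these $j$, add to $Z$ the Hamiltonian lift of a $C^1$-small vector field $v(t_j)\partial_{t_j}$, supported in $0<|t_j|<\delta$ and pointing toward $t_j=0$ at $|t_j|=\delta/2$. The collars remain invariant and their cotangent directions still expand, so the core is unchanged. The part of $S$ where all $|t_j|\ge\delta/2$, truncated at infinity and rounded, is now a Liouville domain $S_0$ completing to the convex completion of $S$.

By hypothesis, there is a function $f$ supported in the interior of $S_0$ such that $(S_0,\lambda+df)$ has slender core; the support is arranged by conjugating with the Liouville flow. Add $d\bigl(f\prod_{j\in J}\kappa(t_j)\bigr)$ to the form on $X_0$, where $\kappa$ has small support and equals $1$ near $0$. As in \cite[Lemma 12.12]{GPS2}, this is a Liouville deformation. It keeps the covering straight and changes nothing near earlier strata. A bounded forward trajectory in $S$ either stays in $S_0$, or eventually stays in the collars, where $f$ vanishes. So the core of $S$ lies in countably many diffeomorphic images of slender sets, and is slender. Its product with a cube in $\RR^J$ is slender too.
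\end{proof}

We identify the interior of $T^*[0,1]$ with $T^*\RR$, with Liouville form $\tau\,dt$. Lagrangians in $X\times T^*\RR$ are then required to lie over bounded intervals.

\begin{lemma}\label{phi}
Given finitely many $Z$-invariant smooth functions $\rho_i$ on $X$ and $\eps>0$, there is a symplectomorphism $\Phi:X\times T^*\RR\to SY$ which changes each $\rho_i$ by less than $\eps$ and identifies the Lagrangians avoiding $\rr\times\RR$, and their wrappings, with those defining $\Ws(X)$. It induces an equivalence $\W(X\times T^*[0,1])=\Ws(X)$.
\end{lemma}

\begin{proof}
Put $\lambda_0=\lambda+\tau\,dt$ and $Z_0=Z+\tau\partial_\tau$. The Liouville form on $SY$ is $\lambda+r\,dz$ with $r>0$. The substitution $r=e^t$, $z=-\tau e^{-t}$ turns it into $\lambda_0-d\tau$, with Liouville field $Z_0+\partial_t$.

Choose a proper function $R:X\times\RR_\tau\to[1,\infty)$ with $Z_0R=R$ where $R$ is large. Let $\Phi$ be the time one flow of $H=\tau\log R$, with the convention $\iota_{X_H}\omega=-dH$. This flow conserves $\tau$ and $R$, so it is complete. Where $R$ is large, the Lie derivative of $\lambda_0$ along $X_H$ is $d(Z_0H-H)=d\tau$. There we obtain $\Phi^*(\lambda_0-d\tau)=\lambda_0$.

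For both Liouville fields, the trajectories on which $R$ stays bounded are those with $\tau=0$ over the unstopped core of $X$. Also, $\Phi$ fixes the $X$-coordinate on $\{\tau=0\}$. So at infinity $\Phi$ induces a contactomorphism from the complement of $\rr\times\RR$ onto $N_X$. On each $X\times T^*[-T,T]$ it is an inclusion of Liouville sectors into $E$, and hence preserves Floer cohomology \cite{GPS1}. Letting $T\to\infty$ gives the equivalence.

Finally, $X_H\rho_i=(\tau/R)\,X_R\rho_i$. Both factors are bounded, being $Z_0$-invariant near infinity. Replacing $R(\,\cdot\,,\tau)$ by $R(\,\cdot\,,\tau/\delta)$ multiplies the first bound by $\delta$ and leaves the second unchanged.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sectorial}]
Deformations and trivial inclusions of sectors induce equivalences \cite[Lemma 3.4]{GPS2}, and a stop away from the collars plays no role in this. So by Lemma \ref{normal} we may assume that the covering is straight with slender core. The hypothesis on $\rr$ makes the relative core slender as well.

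With $\rho_i$ as in Example \ref{straight}, put $V_i(s)=\{\rho_i>s\}$. Let $V_I(s)$ denote the intersections, and $V_\varnothing(s)$ the union. Lemma \ref{phi} gives maps of diagrams, indexed by all $I$ including $\varnothing$,
\[
\W(V_I(2\eps)\times T^*\RR)\to\Ws(V_I(\eps))\to\W(V_I(0)\times T^*\RR).
\]
For small $\eps$ the composite is an equivalence, since after rounding corners it comes from trivial inclusions. The middle diagram is a colimit diagram by Theorem \ref{slender}. A retract of a colimit diagram is a colimit diagram.
\end{proof}

\section{A covering which violates descent}\label{cex}

\subsection{The covering}

Let $A\in SL_2(\ZZ)$ have eigenvalues $e^{\pm\ell}$ with $\ell>0$. Choose linear coordinates with $A(x,y)=(e^{-\ell}x,e^\ell y)$. Let $M$ be the quotient of $T^2\times\RR_u$ by $\sigma(v,u)=(Av,u+\ell)$. The forms $\beta=e^u\,dx$, $e^{-u}dy$, and $du$ descend to $M$. They give fiber coordinates $(a,b,c)$ on $T^*M$ in which the canonical form is
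\[
\lambda_{\mathrm{can}}=a\,e^u\,dx+b\,e^{-u}dy+c\,du .
\]
Choose $\psi:\RR\to[0,1]$ with compact support in $\RR_{>0}$, equal to $1$ on $[1,6]$, and with $|a\psi'(a)|\le1/2$. Put
\[
X=\bigl(T^*M,\ \lambda_{\mathrm{can}}-d(\psi(a)c)\bigr).
\]
Its Liouville field is the canonical one plus the Hamiltonian field of $\psi(a)c$. Since $a=e^{-u}p_x$, $b=e^up_y$, and $c=p_u$, we find
\[
Za=(1-\psi)a,\qquad Zb=(1+\psi)b,\qquad Zc=(1+a\psi')c .
\]
So $Z$ points out of all large sphere bundles. This stays true when $\psi$ is scaled down to $0$, so $X$ is a deformation of the standard $T^*M$. The core is $\{b=c=0,\ 0\le a\le a_1\}\cong M\times[0,a_1]$, where $a_1=\max\psi^{-1}(1)$.

On $\{1\le a\le6\}$ the function $\log a$ is $Z$-invariant, $c$ is linear, and $X_c\log a=-1$. Hence
\[
X_1=\{a\le4\},\qquad X_2=\{a\ge3\}
\]
is a straight sectorial covering. Its walls reduce to the torus bundle examples of Geiges and Mitsumatsu \cite{Ge,Mi}, whose Floer theory is studied in \cite{CLMM}.

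\subsection{A vanishing lemma}

Let $\FF$ be the coefficient field, and put $Q=M\times T^m$. If $\beta$ were closed, the next lemma would be the usual vanishing of Novikov cohomology. It is proportional to a closed form on a cyclic cover, and we bound the error made by cutting that cover off.

\begin{lemma}\label{novikov}
There is a nonzero local system $\D$ on $Q$ such that $\Gamma(Q,\G\otimes\D)=0$ for every $\RR$-constructible complex $\G$ whose microsupport misses $\RR_{>0}\beta$ or misses $\RR_{<0}\beta$.
\end{lemma}

\begin{proof}
Let $\KK$ be the fraction field of $\FF[\pi_1T^2]$. The skew Laurent ring $\KK[\sigma^{\pm1}]$ is a localization of $\FF[\pi_1M]$ and a Noetherian domain. Let $\D$ be its division ring of fractions, viewed as a local system. Put $\hat Q=T^2\times\RR\times T^m$, and regard $\KK$ as a local system on $\hat Q$. Then
\[
H^\bullet(Q,\G\otimes\D)=H^\bullet_c(\hat Q,\G\otimes\KK)\otimes_{\KK[\sigma^{\pm1}]}\D .
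\]
We must show that the module $H^\bullet_c(\hat Q,\G\otimes\KK)$ has rank zero.

We use the following observation twice. Suppose the compactly supported cohomology of an infinite cyclic cover has rank at least $r$ over the Laurent ring. Then the compactly supported cohomology of an open slab of $d$ periods has dimension at least $rd-O(1)$. Indeed, $r$ independent classes come from one bounded slab, and all their translates are linearly independent.

Let $\G_d$ be the extension by zero of the restriction of $\G$ to $\{0<u<d\ell\}\subseteq\hat Q$. By the observation, it suffices to bound $\dim_\KK H^\bullet(\hat Q,\G_d\otimes\KK)$ independently of $d$.

Changing the sign of $x$ if necessary, we may assume that the graph of $dx$ misses $\ms(\G)$. Choose a small generic function $f$ supported in $\{|u|<\ell/3\}$. The graph of $dx+df$ still misses $\ms(\G)$. It meets the subanalytic Lagrangians $\ms(\G_{\{u>0\}})$ and $\ms(\G_{\{u<0\}})$ transversally, in finitely many smooth points over $\{u=0\}$. Let $C$ be the total dimension of the microstalks at these points. Since $\sigma$ multiplies $dx$ by a positive constant, the graph of the closed form
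\[
\theta=dx+df+e^{-d\ell}(\sigma^{-d})^*df
\]
meets $\ms(\G_d)$ transversally, with total microstalk dimension $C$, for every $d\ge1$. Microstalks are locally constant up to shift along the smooth locus \cite[\S7.5]{KS}. So the same is true after adding a small multiple of $dy$ to $\theta$. We may thus assume that $\theta$ is a positive multiple of $d\varphi$, for a map $\varphi:\hat Q\to\RR/\ZZ$ of primitive class.

On the cyclic cover defined by $\varphi$, the lift of $\varphi$ is proper on the support of $\G_d$. Fix a generic level $s$; the cohomology of $\G_d$ on $\varphi^{-1}(s)$ is finite dimensional. By the microlocal Morse lemma \cite[\S5.4]{KS}, the cone of restriction from $\varphi^{-1}[s,s+j]$ to $\varphi^{-1}(s)$ has dimension at most $Cj$. Open slabs of $j$ periods therefore have compactly supported cohomology of dimension at most $Cj+O(1)$. The observation now gives
\[
\dim_{\FF(t)}H^\bullet(\hat Q,\G_d\otimes\FF(t))\le C,
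\]
where $\FF(t)$ has monodromy $t^{[\varphi]}$. This cohomology is that of a specialization of the perfect complex $\Gamma(\hat Q,\G_d\otimes\FF[\pi_1T^2])$ over $\FF[\pi_1T^2]$. By semicontinuity, its generic fiber also has cohomology of dimension at most $C$, as required.
\end{proof}

\subsection{Failure of generation}

For a closed subanalytic isotropic $\Lambda\subseteq S^*Q$, the idempotent completion of $\W(T^*Q,\Lambda)^{\mathrm{op}}$ is the category of compact objects among sheaves microsupported at infinity in $\Lambda$. Cotangent fibers corepresent stalks, and removing the stop is left adjoint to the inclusion of local systems \cite[Theorem 1.1 and Proposition 1.3]{GPS3}. We use the gradings and orientations of that theorem.

\begin{proposition}\label{nosplit}
The Lagrangians in $T^*Q$ whose boundary misses the section $\beta$ of $S^*Q$, together with those whose boundary misses $-\beta$, do not split-generate $\W(T^*Q)$.
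\end{proposition}

\begin{proof}
The functor $\Hom(-,\D)$ on local systems gives an exact functor on $\W(T^*Q)$ which is nonzero on a cotangent fiber. We show that it kills each such Lagrangian $L$.

After a small isotopy, $\partial L$ is real analytic \cite[Chapter 6]{CE}. Let $\Lambda$ be a small positive pushoff of $\partial L$ under an analytic Reeb flow. It still misses $\beta$ or $-\beta$. Let $\F$ be the sheaf corresponding to $L\in\W(T^*Q,\Lambda)$. The wrapping of $L$ into $\Lambda$ is cofinal, so all morphism spaces out of $L$ are finite dimensional. Stalks are corepresented by compact objects, so $\F$ has finite dimensional stalks and is $\RR$-constructible. Its dual $\F^\vee$ has the antipodal microsupport. Lemma \ref{novikov} gives $\Hom(\F,\D)=\Gamma(Q,\F^\vee\otimes\D)=0$. By adjunction, this is the value of our functor on $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
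Include $X\times T^*[0,1]^m$ in $X\times T^*T^m$. The deformation from the latter to the standard $T^*Q$ is constant near the points $\pm R\beta$ for large $R$. Gray's theorem on a large sphere bundle thus gives a Liouville isomorphism $X\times T^*T^m\to T^*Q$ which fixes $\pm\beta$ at infinity. Cutting off its generating Hamiltonian, we may take it to be the identity near the zero section.

Under this isomorphism, Lagrangians in $\{a<5\}$ miss $\beta$ at infinity, and those in $\{a>2\}$ miss $-\beta$. On the other hand, $X\times T^*[0,1]^m$ contains a Lagrangian disk meeting the zero section $Q$ once, transversally. To obtain one, pull back a cotangent fiber by the isomorphism for $m=0$, and take its cylindrized product with a fiber of $T^*[0,1]^m$. Such a disk generates $\W(T^*Q)$ \cite[Theorem 1.14]{GPS2}. By Proposition \ref{nosplit}, it is not split-generated by Lagrangians in $\{a<5\}$ and in $\{a>2\}$. This proves (i).

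For (ii), apply Lemma \ref{phi} with $\eps=1$ to a non-decreasing function of $a$ which equals $a$ on $[2,5]$ and is locally constant outside $[1,6]$. The Lagrangians generating $\Ws(X_1^\circ)$ and $\Ws(X_2^\circ)$ then correspond to Lagrangians in $\{a<5\}$ and $\{a>2\}$. By the case $m=1$ above, they do not split-generate $\Ws(X)$. If both $\Wh(X_i^\circ)$ were generated by these Lagrangians, Theorem \ref{descent} would make them compact generators of $\Wh(X)$. They would then split-generate $\Ws(X)$ by Theorem \ref{compare}, a contradiction.
\end{proof}

\end{document}
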